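\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{claim}{}[section]
\newtheorem{theorem}[claim]{Theorem}
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{corollary}[claim]{Corollary}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Perspectives and Contraction]{Matrix Perspectives and the Contraction of Quantum Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The best constant in the strong data processing inequality with quantum side information is determined for every finite dimensional channel. It is given by a formula in the inverse of the Choi matrix, and it is the same for the perspectives of all non-affine operator convex functions. As an application, the Evans--Schulman noise bound is extended to quantum circuits with arbitrary gates of fan-in $k$. This lowers Razborov's threshold $1-1/k$ to $1-1/(\sqrt{3k+1}-1)$, and the order $k^{-1/2}$ is optimal.
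\end{abstract}
\maketitle

\section{Introduction}

A noisy channel decreases relative entropy, often by a definite factor. To use this factor in a network, one needs it to remain valid when the channel acts on only part of an entangled system. This leads to the complete contraction coefficient of Hirche, Rouz\'e and Stilck Fran\c{c}a \cite{HRF} (see also Gao and Rouz\'e \cite{GR}), and to the conditional coefficients of Hirche, George, Nuradha and Wilde \cite{HGNW}. These are suprema over auxiliary systems of unbounded dimension. Doeblin coefficients provide computable upper bounds \cite{Hi}, \cite{GHNW}, but to my knowledge the exact value has remained open even for the depolarizing channel on one qubit. We find it for every channel. The method is that of Effros \cite{Eff}, who regarded relative entropy as the perspective of commuting left and right multiplications, and applied the Jensen inequality of Hansen and Pedersen.

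We then turn to noisy circuits whose gates have $k$ inputs. Razborov \cite{Ra} proved that they forget their input if the depolarizing rate exceeds $1-1/k$. Kempe, Regev, Unger and de Wolf \cite{KRUW} reached the classical order $1-\Theta(k^{-1/2})$ for unitary gates, leaving open the case of general gates. Our formula settles that case. The last section indicates what the method leaves undecided.

All systems are finite dimensional, but no bound is placed on the dimension of the side information.

\section{Classical and quantum contraction coefficients}

If $f$ is convex on $(0,\infty)$ and $f(1)=0$, the divergence of two strictly positive probability vectors is the sum of perspectives
\[
D_f(p\|q)=\sum_i f(p_i/q_i)\,q_i .
\]
The \emph{contraction coefficient} of a stochastic matrix $W=[W(y|x)]$ is the least $\eta$ for which $D_f(Wp\|Wq)\le \eta D_f(p\|q)$ always holds. Choi, Ruskai and Seneta \cite{CRS} proved that it is the same for all non-affine operator convex $f$. When the entries of $W$ are positive, it equals
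\begin{equation}\label{classical}
1-\min_{p}\sum_y\Big(\sum_x \frac{p_x}{W(y|x)}\Big)^{-1},
\end{equation}
where $p$ runs over the probability vectors \emph{supported on at most two points} (see \cite{PW}, \cite{OP}). For quantum channels without side information, the corresponding coefficients do depend on $f$ (see \cite{LR}, \cite{HR}).

We give $M_N$ the inner product $\langle X,Y\rangle=\Tr XY^*$. For $\rho,\sigma>0$, the operators $L(X)=\rho X$ and $R(X)=X\sigma$ are strictly positive and commute. The perspective $g(L,R)=f(L/R)R$ determines Petz's divergence
\[
D_f(\rho\|\sigma)=\langle g(L,R)(I),I\rangle .
\]
This is homogeneous of degree one and additive over direct sums. For $f(x)=x\log x$ it is the relative entropy, and for $f(x)=a+bx$ it is $a\Tr\sigma+b\Tr\rho$. Affine terms will cancel from all of our inequalities, so we no longer require $f(1)=0$. Every operator convex function on $(0,\infty)$ has the form
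\begin{equation}\label{rep}
f(x)=a+bx+\int_{[0,1]}\frac{(x-1)^2}{sx+1-s}\,d\mu(s)
\end{equation}
for a finite positive measure $\mu$, and each such function is operator convex (see \cite{LR}).

\begin{theorem}[Hansen and Pedersen \cite{HP}]\label{HP}
Let $\varphi$ be operator convex on $[0,\infty)$ with $\varphi(0)\le0$. If $X\ge0$ and $A$ is a rectangular matrix with $A^*A\le I$, then $\varphi(A^*XA)\le A^*\varphi(X)A$.
\end{theorem}

The next argument is that of Petz \cite{Pe} and Effros \cite{Eff}. We repeat it because we shall need it for a map $T$ which \emph{is not positive}. (I recall that C.~Zhu and X.~Wang have used non-positive maps in a similar way to construct channels of zero capacity; this attribution is from memory.)

\begin{theorem}\label{transfer}
Let $\rho,\sigma\in M_N$ and $\rho',\sigma'\in M_{N'}$ be strictly positive density matrices. Suppose that $T:M_N\to M_{N'}$ is linear, $T(I)=I$, and for all $H$,
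\[
\Tr\rho'\,T(H)T(H)^*\le\Tr\rho HH^*,\qquad
\Tr\sigma'\,T(H)^*T(H)\le\Tr\sigma H^*H .
\]
Then $D_f(\rho\|\sigma)\le D_f(\rho'\|\sigma')$ for every operator convex $f$.
\end{theorem}

\begin{proof}
For $0<s<1$, the integrand in (\ref{rep}) differs by an affine function from $s^{-2}\varphi$, where
\[
\varphi(x)=\frac1{sx+1-s}-\frac1{1-s}.
\]
The cases $s=0,1$ follow by continuity, so it suffices to treat $\varphi$. This function is operator convex and operator decreasing on $[0,\infty)$, and $\varphi(0)=0$. The hypotheses say that $T^*L'T\le L$ and $T^*R'T\le R$. Thus $A=(R')^{1/2}TR^{-1/2}$ satisfies $A^*A\le I$ and $A^*(L'/R')A\le L/R$. If $g$ is the perspective of $\varphi$, Theorem \ref{HP} gives
\begin{align*}
g(L,R)&\le R^{1/2}\varphi\big(A^*(L'/R')A\big)R^{1/2}\\
&\le R^{1/2}A^*\varphi(L'/R')AR^{1/2}=T^*g(L',R')T .
\end{align*}
We evaluate these quadratic forms at $I$.
\end{proof}

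A \emph{channel} is a completely positive trace preserving map $\Phi:M_n\to M_m$. On taking $T=\Phi^*$ one recovers the monotonicity of $D_f$ under channels. We assume that $\Phi(I)>0$, as can be arranged by shrinking the output space. We let $\Phi$ and $\Phi^*$ act entrywise on block matrices, so that $\Phi$ also denotes $\mathrm{id}\otimes\Phi$. The partial traces over the first and second factors are $\Tr_1$ and $\Tr_2$. If $\rho\in M_r\otimes M_n$, then $\bar\rho=\Tr_2\rho$ is the state of the side information.

We define $\eta_f(\Phi)$ to be the least $\eta\ge0$ such that
\begin{equation}\label{sdpi}
D_f(\Phi(\rho)\|\Phi(\sigma))\le\eta\,D_f(\rho\|\sigma)+(1-\eta)\,D_f(\bar\rho\|\bar\sigma)
\end{equation}
for all $r$ and all strictly positive density matrices $\rho,\sigma\in M_r\otimes M_n$. The right side is the divergence at the output of a channel that transmits with probability $\eta$ and otherwise reports an erasure. The \emph{complete contraction coefficient} is obtained by taking $f(x)=x\log x$ and admitting only pairs with $\bar\rho=\bar\sigma$, for which the last term vanishes.

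\section{The inverse of Choi's matrix}

Given a strictly positive $J\in M_n\otimes M_m$ and density matrices $\tau\in M_n$, $\omega\in M_m$, we let
\[
F(\tau)=\Tr_1\big[(\tau\otimes I)J^{-1}\big],\qquad
N(\omega)=\Tr_2\big[(I\otimes\omega)J^{-1}(I\otimes\omega)\big].
\]
Then $F(\tau)>0$, $N(\omega)\ge0$, and $\Tr\tau N(\omega)=\Tr\omega F(\tau)\omega$. We define
\begin{equation}\label{kappa}
\kappa(J)=\min_\tau\Tr\big[F(\tau)^{-1}\big].
\end{equation}
This function of $J$ is increasing and homogeneous of degree one. We extend it to $J\ge0$ by $\kappa(J)=\lim_{\varepsilon\downarrow0}\kappa(J+\varepsilon I)$. For a channel we write $\kappa(\Phi)=\kappa(J)$, where $J=\sum E_{ij}\otimes\Phi(E_{ij})$ is the Choi matrix.

\begin{theorem}\label{main}
For every channel $\Phi:M_n\to M_m$ and every non-affine operator convex function $f$,
\[
\eta_f(\Phi)=1-\kappa(\Phi).
\]
The complete contraction coefficient has the same value, and for it one need only consider side information of dimension $n^2$.
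\end{theorem}

The proof uses three lemmas. The first is a dual form of (\ref{kappa}).

\begin{lemma}\label{dual}
If $J>0$, then $\kappa(J)^{-1}=\min_\omega\|N(\omega)\|$.
\end{lemma}

\begin{proof}
Let $\tau$ attain the minimum $\kappa=\kappa(J)$, and put $F=F(\tau)$. For any $\omega$, the Cauchy--Schwarz inequality gives
\[
1=(\Tr\omega)^2\le\Tr F^{-1}\,\Tr\omega F\omega\le\kappa\|N(\omega)\|.
\]
Differentiating along the segment from $\tau$ to any density matrix $\tau'$, we find that $\Tr F^{-2}F(\tau')\le\Tr F^{-1}=\kappa$. The density matrix $\omega=\kappa^{-1}F^{-1}$ therefore satisfies $\Tr\tau'N(\omega)\le\kappa^{-1}$ for all $\tau'$.
\end{proof}

It follows that $\kappa^{-1}$ is the value of a semidefinite program: one minimizes $c$ over density matrices $\omega$ and self-adjoint $X$, subject to
\[
\begin{pmatrix}J&I\otimes\omega\\ I\otimes\omega&X\end{pmatrix}\ge0,\qquad \Tr_2X\le cI .
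\]
The number $\log\|N(\omega)\|$ is the geometric R\'enyi divergence of order two between the constant channel with output $\omega$ and $\Phi$ (see Fang and Fawzi \cite{FF}). The second lemma converts it into a remainder term for the Schwarz inequality.

\begin{lemma}\label{schwarz}
Suppose that $\Phi$ has Choi matrix $J>0$, and that $\omega$ attains the minimum in Lemma \ref{dual}. Then $0<\kappa(\Phi)\le1$. Given $H\in M_r\otimes M_m$, let
\[
Y=\Phi^*(H),\qquad c(H)=\Tr_2[(I\otimes\omega)H],\qquad C=c(H)\otimes I_n .
\]
For $0<t<\kappa(\Phi)$ we have
\begin{equation}\label{remainder}
Y^*Y+\frac t{1-t}(Y-C)^*(Y-C)\le\Phi^*(H^*H).
\end{equation}
\end{lemma}

\begin{proof}
We identify an $m\times n$ matrix $K$ with the vector $\sum e_i\otimes Ke_i$. Let $V_a$ and $W_a$ $(1\le a\le nm)$ be the matrices corresponding to the columns of $J^{1/2}$ and of $(I\otimes\omega)J^{-1/2}$, respectively. Comparing Choi matrices, we see that
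\[
\sum V_aXV_a^*=\Phi(X),\qquad \sum V_aXW_a^*=(\Tr X)\,\omega ,
\]
and that $\sum W_a^*W_a$ is the transpose of $N(\omega)$. Define $V\xi=\sum V_a\xi\otimes e_a$ and $W\xi=\sum W_a\xi\otimes e_a$. For $h\in M_m$ we then have
\[
V^*(h\otimes I)V=\Phi^*(h),\qquad W^*(h\otimes I)V=(\Tr\omega h)I,\qquad W^*W\le\kappa^{-1}I .
\]
In particular $V^*V=W^*V=I$. Hence $U=V-W$ satisfies
\[
U^*V=0,\qquad U^*U=W^*W-I\le(\kappa^{-1}-1)I .
\]
This shows that $\kappa\le1$, and $\kappa>0$ is clear from (\ref{kappa}). Since $U$ and $V$ have orthogonal ranges and $\|U\|^2\le(1-t)/t$,
\[
VV^*+\frac t{1-t}UU^*\le I .
\]
We tensor this with $I_r$, and multiply on the right by $B=(H\otimes I)(I_r\otimes V)$ and on the left by $B^*$. Since $(I_r\otimes V)^*B=Y$, $(I_r\otimes U)^*B=Y-C$, and $B^*B=\Phi^*(H^*H)$, the result is (\ref{remainder}).
\end{proof}

For the converse we separate the left multiplication from the right one. The side information allows us to place them in different blocks, and then to make one block small.

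\begin{lemma}\label{left}
Suppose that (\ref{sdpi}) holds for some $\eta$ and some non-affine operator convex $f$. Let $A\in M_r\otimes M_n$ be strictly positive, and let $Z$ be a column of $r$ matrices in $M_n$, each of trace zero. Then
\begin{equation}\label{leftineq}
\Tr\Phi(Z)^*\Phi(A)^{-1}\Phi(Z)\le\eta\,\Tr Z^*A^{-1}Z .
\end{equation}
If $f(x)=x\log x$, it is enough to assume (\ref{sdpi}) for pairs in $M_{r+1}\otimes M_n$ with $\bar\rho=\bar\sigma$.
\end{lemma}

\begin{proof}
We first reduce to the case $f''(x)=x^{\alpha-2}$. This step is unnecessary for $x\log x$, which already has that form with $\alpha=1$.

The inequality (\ref{sdpi}) extends to all strictly positive $\rho,\sigma$. Indeed, by homogeneity we may suppose that both traces are less than one. We then add one dimension to the side information, and complete $\rho$ and $\sigma$ to density matrices by multiples of $I_n$ in the new block. That block contributes the same amount to each of the three divergences, and so it cancels. Replacing $\rho$ by $\lambda\rho$, we conclude that $x\mapsto f(\lambda x)$ also satisfies (\ref{sdpi}) for each $\lambda>0$.

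Keeping $\eta$ and $\Phi$ fixed, let $\mathcal K$ be the set of functions $u=f''/f''(1)$, where $f$ is non-affine, operator convex, and satisfies (\ref{sdpi}). By (\ref{rep}), these are the functions
\[
u(x)=\int(sx+1-s)^{-3}\,d\mu(s)
\]
with $\mu$ in a weak$^*$ closed convex set of probability measures on $[0,1]$. Thus $\mathcal K$ is non-empty, convex, and compact for locally uniform convergence. The maps
\[
(\gamma_\lambda u)(x)=u(\lambda x)/u(\lambda)
\]
form a group of homeomorphisms of $\mathcal K$. By the Schauder--Tychonoff theorem, each has a non-empty compact set of fixed points. For $\lambda=\exp(2^{-j})$ these sets decrease with $j$, so they have a common point $u$. Then $u(\lambda x)=u(\lambda)u(x)$ for a dense set of $\lambda$, and hence $u(x)=x^{\alpha-2}$ for some real $\alpha$. Exchanging $\rho$ and $\sigma$ replaces $f(x)$ by $xf(1/x)$, and $\alpha$ by $1-\alpha$. We may therefore assume that $f''(x)=x^{\alpha-2}$ with $\alpha\ge1/2$.

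Now let $B\in M_n$ be strictly positive, let $b>0$, and for small real $\varepsilon$ put
\begin{equation}\label{pair}
\rho_\varepsilon=\begin{pmatrix}A&\varepsilon Z\\ \varepsilon Z^*&B\end{pmatrix}=\rho_0+\varepsilon X,
\qquad
\sigma=\begin{pmatrix}A&0\\0&bB\end{pmatrix}.
\end{equation}
Choose an orthonormal basis $(v_j)$ made up of eigenvectors of $A$ and of $B$, and write $\rho_0v_j=x_jv_j$, $\sigma v_j=y_jv_j$. By the definition of the perspective,
\[
D_f(\rho_\varepsilon\|\sigma)=\sum_j\langle h_j(\rho_\varepsilon)v_j,v_j\rangle,\qquad h_j(x)=y_jf(x/y_j).
\]
The functions $h_j$ are analytic, and $X_{jj}=0$. Expanding the resolvent in Cauchy's formula gives
\[
\langle h_j(\rho_\varepsilon)v_j,v_j\rangle=h_j(x_j)+\varepsilon^2\sum_ih_j[x_j,x_j,x_i]\,|X_{ij}|^2+O(\varepsilon^3),
\]
where the brackets denote divided differences. Since $h_j''=y_j^{1-\alpha}f''$, we obtain
\[
D_f(\rho_\varepsilon\|\sigma)=d_0+\varepsilon^2\langle w(L_A,R_B)Z,Z\rangle+O(\varepsilon^3).
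\]
Here $L_AZ=AZ$, $R_BZ=ZB$, $d_0=f(1)\Tr A+bf(1/b)\Tr B$, and
\[
w(p,q)=p^{1-\alpha}f[p,p,q]+(bq)^{1-\alpha}f[q,q,p].
\]
The same expansion applies to $\Phi(\rho_\varepsilon)$ and $\Phi(\sigma)$, with the same $d_0$. The entries of $Z$ have trace zero, so $D_f(\bar\rho_\varepsilon\|\bar\sigma)=d_0$. It follows from (\ref{sdpi}) that
\begin{equation}\label{second}
\langle w(L_{\Phi(A)},R_{\Phi(B)})\Phi(Z),\Phi(Z)\rangle\le\eta\,\langle w(L_A,R_B)Z,Z\rangle .
\end{equation}

We take $B=\theta I$. If $\alpha\ne1$, we first let $b^{1-\alpha}\to0$, which removes the second term of $w$. We then let $\theta\to0$. For fixed $p,q>0$ we have $p^{1-\alpha}f[p,p,\theta q]\to(\alpha p)^{-1}$, and (\ref{leftineq}) follows. If $\alpha=1$, we take $b=1$. Then
\[
w(p,q)=\frac{\log p-\log q}{p-q},\qquad
\lim_{\theta\to0}\frac{w(p,\theta q)}{\log(1/\theta)}=\frac1p ,
\]
and again we obtain (\ref{leftineq}). In this case $\bar\rho_\varepsilon=\bar\sigma$, and both matrices may be divided by their common trace. This proves the last assertion.
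\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $J>0$, and let $0<t<\kappa=\kappa(\Phi)$. In the notation of Lemma \ref{schwarz}, define
\[
T(H)=G\oplus c(H),\qquad G=\frac{Y-tC}{1-t}.
\]
The map $T$ is linear and unital, and it preserves adjoints. Expanding and using (\ref{remainder}), we have
\[
(1-t)G^*G+tC^*C=Y^*Y+\frac t{1-t}(Y-C)^*(Y-C)\le\Phi^*(H^*H).
\]
Thus for any density matrix $\rho$, the density matrix $\rho'=(1-t)\rho\oplus t\bar\rho$ satisfies
\[
\Tr\rho'\,T(H)^*T(H)\le\Tr\Phi(\rho)H^*H .
\]
Since we may replace $H$ by $H^*$, both hypotheses of Theorem \ref{transfer} hold, and
\[
D_f(\Phi(\rho)\|\Phi(\sigma))\le D_f(\rho'\|\sigma')=(1-t)D_f(\rho\|\sigma)+tD_f(\bar\rho\|\bar\sigma).
\]
Letting $t\to\kappa$, we obtain (\ref{sdpi}) with $\eta=1-\kappa$.

Conversely, suppose that $\eta\ge0$ satisfies either hypothesis of Lemma \ref{left}, the second with $r=n^2-1$. We may assume that $n\ge2$, since otherwise $\kappa=1$. The positive matrix
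\[
\Gamma=I_n\otimes\sum E_{ij}\otimes E_{ij}\in M_{n^2}\otimes M_n
\]
satisfies $\bar\Gamma=I$ and $\Phi(\Gamma)=I_n\otimes J$. Let $\tau$ attain the minimum in (\ref{kappa}), and choose a unit vector $e\in\mathbb C^n\otimes\mathbb C^n$ with $\langle(I\otimes X)e,e\rangle=\Tr\tau X$ for all $X$. Relative to $\mathbb C^{n^2}=e^\perp\oplus\mathbb Ce$, write
\[
\Gamma=\begin{pmatrix}P&Z\\Z^*&Q\end{pmatrix}.
\]
Since $\bar\Gamma=I$, the entries of the column $Z$ have trace zero, and $\Tr Q=1$. The lower right corner of $\Phi(\Gamma)^{-1}=I_n\otimes J^{-1}$ is $F(\tau)$. By the formula for the inverse of a block matrix,
\[
F(\tau)^{-1}=\Phi(Q)-\Phi(Z)^*\Phi(P)^{-1}\Phi(Z),
\]
and therefore $\Tr\Phi(Z)^*\Phi(P)^{-1}\Phi(Z)=1-\kappa$. On the other hand, $\Gamma\ge0$ implies that $Z^*(P+\delta I)^{-1}Z\le Q$ for $\delta>0$. We apply (\ref{leftineq}) to $A=P+\delta I$ and let $\delta\to0$. Since $\Phi(P)>0$, this gives $1-\kappa\le\eta$.

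If $J$ is singular, let
\[
\Phi_\varepsilon(X)=\frac{\Phi(X)+\varepsilon(\Tr X)I}{1+m\varepsilon}.
\]
Its Choi matrix is strictly positive, and $\kappa(\Phi_\varepsilon)\to\kappa(\Phi)$. For fixed $\rho,\sigma$ we may pass to the limit in (\ref{sdpi}), which gives the upper bound. Moreover $\Phi_\varepsilon$ is $\Phi$ followed by another channel. By monotonicity, any constant valid for $\Phi$ is valid for $\Phi_\varepsilon$, and hence is at least $1-\kappa(\Phi_\varepsilon)$. Letting $\varepsilon\to0$ gives the lower bounds.
\end{proof}

From now on we write $\eta(\Phi)=1-\kappa(\Phi)$. If $J\ge I\otimes X$ with $X\ge0$, then $\kappa(J)\ge\kappa(I\otimes X)=\Tr X$, and we recover the Doeblin bound of \cite{Hi}.

\begin{corollary}
Let $\Phi$ carry a system $A$ to a system $B$. Then $\eta(\Phi)$ is the least $\eta\ge0$ for which the conditional mutual informations satisfy
\[
I(U:B\,|\,S)\le\eta\,I(U:A\,|\,S)
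\]
for all states on $USA$, where $U$ and $S$ are arbitrary quantum systems.
\end{corollary}

\begin{proof}
Applying (\ref{sdpi}) to $\rho_{USA}$ and $\rho_U\otimes\rho_{SA}$, with side information $US$, we get
\[
I(U:SB)\le\eta I(U:SA)+(1-\eta)I(U:S).
\]
This is the required inequality, and it extends to singular states by continuity. Conversely, let $U$ be a fair bit that selects one of the normalized matrices $\rho_{\pm\varepsilon}$ in (\ref{pair}). Then $I(U:S)=0$, and the terms of order $\varepsilon^2$ give (\ref{second}) with $\alpha=b=1$. The proof of the lower bound continues as before.
\end{proof}

For classical coefficients, Polyanskiy and Wu \cite{PW} proved that $1-\eta(W^{\otimes N})\ge(1-\eta(W))^N$. With quantum side information this becomes an identity.

\begin{corollary}
For any two channels,
\[
1-\eta(\Phi_1\otimes\Phi_2)=(1-\eta(\Phi_1))(1-\eta(\Phi_2)).
\]
\end{corollary}

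\begin{proof}
Suppose that $J_1,J_2>0$. Product matrices $\tau$ in (\ref{kappa}) show that $\kappa(J_1\otimes J_2)\le\kappa(J_1)\kappa(J_2)$, and product matrices $\omega$ in Lemma \ref{dual} give the reverse inequality. In general we apply this to $J_i+\varepsilon I$. Their tensor product lies between $J_1\otimes J_2$ and $J_1\otimes J_2+O(\varepsilon)I$, so we may let $\varepsilon\to0$.
\end{proof}

A stochastic matrix $W$ defines a channel whose Choi matrix is diagonal, with entries $W(y|x)$. Theorem \ref{main} then gives the expression (\ref{classical}), but \emph{with no restriction on the support of $p$}. The difference can be as large as possible.

\begin{corollary}
Let $W$ send each of $n\ge3$ letters to one of the other letters, chosen uniformly. Its classical contraction coefficient is at most $1/(n-1)$, whereas its complete contraction coefficient is $1$.
\end{corollary}

\begin{proof}
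The classical coefficient is at most the largest total variation distance between two of the distributions $W(\cdot|x)$ (see \cite{CI}), and here that distance is $1/(n-1)$. For $J+\varepsilon I$ and $\tau=I/n$, the zeros $W(y|y)=0$ imply that $F(\tau)\ge(n\varepsilon)^{-1}I$. Thus $\kappa(J+\varepsilon I)\le n^2\varepsilon$.
\end{proof}

Comparing $W$ with an erasure channel, we see that the less noisy order and its complete version \cite{HRF} already differ for classical channels.

\begin{corollary}\label{depol}
For $0\le\lambda<1$, the depolarizing channel $\Delta_\lambda(X)=\lambda X+(1-\lambda)(\Tr X)I/d$ on $M_d$ satisfies
\[
\eta(\Delta_\lambda)=\frac{(d^2-1)\lambda^2}{1+(d^2-2)\lambda}.
\]
\end{corollary}

\begin{proof}
The matrix $J$ has eigenvalue $(1+(d^2-1)\lambda)/d$ on the vector $\sum e_i\otimes e_i$, and $(1-\lambda)/d$ on its orthogonal complement. Both partial traces of $J^{-1}$ are scalar. Taking $\tau=I/d$ in (\ref{kappa}) and $\omega=I/d$ in Lemma \ref{dual}, we obtain matching bounds, and
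\[
\kappa=\frac{d^3}{\Tr J^{-1}}=\frac{(1-\lambda)(1+(d^2-1)\lambda)}{1+(d^2-2)\lambda}.\qedhere
\]
\end{proof}

\section{Evans and Schulman's bound}

Evans and Schulman \cite{ES1} showed that a classical signal decays exponentially in a circuit of fan-in $k$ when the contraction coefficient of the noise is less than $1/k$. Polyanskiy and Wu \cite{PW} recast this as a percolation argument, which we follow (for quantum networks see also \cite{HGNW}). What is needed for quantum circuits is the value of the constant. For a depolarized qubit the Doeblin bound is $\lambda$, which leads only to Razborov's condition $k\lambda<1$. By Corollary \ref{depol}, the true value is $3\lambda^2/(1+2\lambda)$.

A \emph{circuit of fan-in $k$ with noise $\Phi:M_2\to M_2$} is a sequence of layers of the following kind. First $\Phi$ acts on every qubit. The qubits are then divided into groups of size at most $k$, and each group enters an arbitrary channel with any number of output qubits. Empty groups are allowed. The gates may thus measure, discard, or prepare fresh qubits, and the width is unrestricted.

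\begin{theorem}\label{circuit}
Let $\rho$ and $\sigma$ be the outputs of such a circuit of depth $\ell$ on any two input states. Their restrictions to any set $S$ of output qubits satisfy
\[
\|\rho_S-\sigma_S\|_1^2\le8\,|S|\,\big(k\,\eta(\Phi)\big)^\ell .
\]
\end{theorem}

\begin{proof}
The function $f(x)=(\sqrt x-1)^2$ is operator convex, and
\[
D_f(\rho\|\sigma)=\|\rho^{1/2}-\sigma^{1/2}\|_2^2\le2 .
\]
This is continuous on all pairs of density matrices, so monotonicity and (\ref{sdpi}) hold without strict positivity. For a set $S$ of qubits present after layer $j$, let $h_j(S)$ be the divergence of the two states restricted to $S$. Since $h_0(\emptyset)=0$, we have $h_0(S)\le2|S|$.

For $j\ge1$, let $S^-$ consist of the inputs to those gates of layer $j$ that have an output in $S$. Then $|S^-|\le k|S|$. By monotonicity, $h_j(S)$ is at most the divergence on $S^-$ just after the noise. We apply (\ref{sdpi}) to each qubit of $S^-$ in turn, regarding the remaining ones as side information. This gives
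\[
h_j(S)\le\mathbb E\,h_{j-1}(S'),
\]
where $S'$ contains each element of $S^-$ independently with probability $\eta=\eta(\Phi)$. Since $\mathbb E|S'|\le k\eta|S|$, induction shows that $h_j(S)\le2|S|(k\eta)^j$.

Finally, put $X=\rho_S^{1/2}-\sigma_S^{1/2}$ and $Y=\rho_S^{1/2}+\sigma_S^{1/2}$. Then $\rho_S-\sigma_S=(XY+YX)/2$, and so $\|\rho_S-\sigma_S\|_1\le\|X\|_2\|Y\|_2\le2h_\ell(S)^{1/2}$.
\end{proof}

\begin{corollary}
Suppose that the noise is depolarizing, with rate
\[
p=1-\lambda>1-\frac1{\sqrt{3k+1}-1}.
\]
Then there is a $c<1$, depending only on $k$ and $p$, such that $\|\rho_S-\sigma_S\|_1^2\le8|S|c^\ell$ for every circuit of fan-in $k$ and depth $\ell$.
\end{corollary}

\begin{proof}
The hypothesis is equivalent to $3k\lambda^2<1+2\lambda$. We take $c=k\eta(\Delta_\lambda)$.
\end{proof}

For $k=2$ the condition is $p>(5-\sqrt7)/6\approx0.392$, in place of Razborov's $p>1/2$. The figure $0.357$ in \cite{KRUW} concerns a different model, in which the two-qubit gates are unitary and a single output qubit is measured.

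The order $k^{-1/2}$ cannot be improved, as the classical majority tree shows (see \cite{ES2}). Let $k$ be odd, and let each gate measure its inputs and return their majority. If all the leaves carry the same bit, the bias evolves under an increasing map of $[0,1]$ that fixes $0$, with derivative
\[
\lambda k\binom{k-1}{(k-1)/2}2^{1-k}\sim\lambda\sqrt{2k/\pi}
\]
at that point. When this exceeds $1$, the bias stays bounded away from zero at every depth. For even $k$ one may use gates with $k-1$ inputs. The critical value of $\lambda$ for arbitrary quantum gates therefore lies between $(1+o(1))/\sqrt{3k}$ and $(1+o(1))\sqrt{\pi/(2k)}$.

\section{Complete inequalities}

As often happens in matrix convexity, an inequality has become simpler on being imposed at all matrix levels. Without side information, the quantum contraction coefficients depend on $f$. With it, the theorem of Choi, Ruskai and Seneta is restored, and the common value can be read from the Choi matrix.

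Theorem \ref{main} decides when an erasure channel is completely less noisy than a given channel. We have not obtained a criterion for an arbitrary pair of channels. The limit in Lemma \ref{left} retains only the left multiplication, whereas Theorem \ref{transfer} needs a single map $T$ that controls both sides. For erasures these requirements agree because the optimal $\omega$ is self-adjoint. Nor does our lower bound apply when $\sigma$ must be the product of $\bar\rho$ with a fixed state, as in the complete logarithmic Sobolev inequalities of \cite{GR}. Finally, the exact constant in the noise threshold remains to be found.

\end{document}
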